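\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nnz}{\mathsf{nnz}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\up}{\mathsf{up}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand\bpf[1][]{\smallskip\noindent{\bf Proof#1.}\quad}
\newcommand\epf{\hfill$\Box$\medskip}
\newcommand{\problem}[2]{\par\medskip\noindent\parbox{\textwidth}{{\sf\large #1}\quad #2}\par\smallskip}

\begin{document}

\title{Generic sparse null spaces and the densest $k$-subgraph problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We prove that {\sf densest $k$-subgraph} cannot be approximated within a factor $2^{\log^{1/3-\eps}n}$ unless NP has quasi-polynomial time algorithms. The same construction shows that {\sf sparse null space} is hard to approximate within a factor $2^{\log^{1-\eps}n}$ even on generic matrices, a restriction under which {\sf matrix sparsification} is solvable exactly.
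\end{abstract}

\section{Introduction}

This paper concerns the {\sf sparse null space} problem for matrices with no numerical coincidences, and the graph problem {\sf densest $k$-subgraph} that lies behind it.

In {\sf sparse null space} one is given a matrix and seeks a basis of its null space with few nonzero entries. In {\sf matrix sparsification} one seeks such a basis for its column space. Both are NP-hard \cite{CP-86,M-83}. Gottlieb and Neylon \cite{GN-10} showed that the two are equivalent. Building on \cite{ABSS-97}, they also showed that both are hard to approximate within $2^{\log^{0.5-o(1)}n}$, unless NP has quasi-polynomial time algorithms. Much more is now known about finding a single sparse null vector. Over the reals this is hard to approximate within any constant \cite{BGLR-25}, and Hair and Sahai \cite{HS-26} recently proved it NP-hard to approximate within $n^{1-\eps}$ over every field.

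Gottlieb and Neylon asked which assumptions on the input make these problems tractable. The classical candidate is the {\em matching property}, which says that the rank of every submatrix is as large as its pattern of nonzeros allows. Almost every matrix with a given pattern has this property. Under it, Hoffman and McCormick \cite{HM-84} solve {\sf matrix sparsification} exactly in polynomial time, and the standard heuristics for {\sf sparse null space} are likewise built on bipartite matchings \cite{CP-87,GH-87}. The equivalence between the two problems does not preserve the property, and finding a sparsest null vector remains NP-hard under it \cite{M-83}. However, the approximation lower bounds above say nothing about this case, since their sparse solutions come from coincidences among the entries. With the matching property, a set of columns is dependent only when some subset of it meets fewer rows than it has members. One is therefore looking for a small, dense piece of a bipartite graph.

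The basic problem of that kind is {\sf densest $k$-subgraph}: choose $k$ vertices of a graph so as to induce as many edges as possible. The best known approximation factor is $n^{1/4+\eps}$ \cite{BCCFV-10}, and lower bounds have been notoriously difficult to obtain. Feige \cite{F-02} excluded an approximation scheme under an average-case assumption. Khot \cite{K-06} did so assuming that NP has no randomized subexponential algorithms. Raghavendra and Steurer \cite{RS-10} excluded all constant factors under the small-set expansion hypothesis. Following \cite{BKRW-17}, Manurangsi \cite{M-17} obtained a factor $n^{1/(\log\log n)^{O(1)}}$ under the exponential time hypothesis. To our knowledge, not even a factor of $2$ has been excluded under the assumption that NP has no quasi-polynomial time algorithms. The situation is similar for the hypergraph variant {\sf minimum $k$-union} \cite{CDM-17}.

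\medskip\noindent{\bf Our contribution.}
We give one reduction that applies to all of these problems. Fix $\eps>0$.
\begin{itemize}
\item {\sf densest $k$-subgraph} and {\sf minimum $k$-union} cannot be approximated within $2^{\log^{1/3-\eps}n}$, unless NP has deterministic quasi-polynomial time algorithms (Theorem~\ref{thm:dks} and Corollary~\ref{cor:mku}).
\item {\sf sparse null space} cannot be approximated within $2^{\log^{1-\eps}n}$ on matrices with the matching property, unless NP has randomized quasi-polynomial time algorithms (Theorem~\ref{thm:sns}). The hard pattern is produced deterministically, and randomness is used only to fill in its entries.
\end{itemize}
The second result shows that the assumption which makes {\sf matrix sparsification} easy leaves {\sf sparse null space} very hard. Our reductions take quasi-polynomial time, so we do not prove NP-hardness. Our factor for {\sf densest $k$-subgraph} is smaller than Manurangsi's, but it rests on a far weaker assumption.

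Our starting point is the introductory reduction of Hair and Sahai \cite[Section 2]{HS-26}. From it we take the labeling of axis-parallel planes by polynomials, the evaluation nodes $(X-a)^\rho$, the use of the Kalev--Ta-Shma expander \cite{KT-22} to make restrictions nearly injective, and the method of following a label along coordinate paths. Their argument analyzes an exact solution to a system of linear equations. We must instead analyze an arbitrary subgraph, which may have only a tiny fraction of the intended density. The new ingredients are a product graph in which nearly all edges of a small subgraph can be decoded, and an entropy argument that turns density into approximate symmetry in one coordinate. Selecting a coordinate by entropy is familiar from parallel repetition \cite{R-98}, and entropy was applied to dense subgraphs in \cite{BKRW-17}. Apart from textbook facts, everything we use is proved below.

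Section~\ref{sec:pre} fixes notation and states the problems. Section~\ref{sec:gap} contains the main construction. In Section~\ref{sec:hard} we derive the hardness results from it. Appendix~\ref{app:ldt} proves a standard low-degree test.

\section{Preliminaries}\label{sec:pre}

We collect here the notation and standard facts that we need, and define the three problems.

\subsection{Linear algebra and notation}

\noindent{\bf Matrices.}
We write $\nnz(A)$ for the number of nonzero entries of $A$. A {\em full null matrix} for $A$ is a matrix whose columns form a basis of the null space of $A$. A {\em pattern} is a $0/1$ matrix $P$, and $A$ {\em realizes} $P$ if its nonzero entries are exactly at the ones of $P$. A column {\em meets} the rows in which it is nonzero. The {\em term rank} of a matrix is the largest number of nonzero entries with no two in the same row or column. A matrix has the {\em matching property} if the rank of each submatrix equals its term rank.

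\medskip\noindent{\bf Graphs.}
In a bipartite graph $G=(L,R,E)$, let $\Gamma(S)$ be the set of neighbors of $S\subseteq L$, and let $e(S,T)$ be the number of edges between $S$ and $T\subseteq R$. The source of all our reductions is the NP-complete problem of deciding whether a simple graph is $3$-colorable.

\medskip\noindent{\bf Probability.}
We write $\log$ for the binary logarithm. Shannon entropy $\Ent$ and Kullback--Leibler divergence use natural logarithms. Two distributions are {\em within $\theta$} if their total variation distance is at most $\theta$. By Pinsker's inequality, distributions with divergence at most $2\theta^2$ are within $\theta$. We also use the Schwartz--Zippel lemma: a nonzero polynomial of total degree $D$ over a field vanishes on at most a $D/|\mathcal U|$ fraction of any grid $\mathcal U^d$.

\subsection{Optimization problems}

For each problem $F$ we list the instances $\mathcal I_F$, the solutions $S_F$ and the objective $m_F$. The second problem is a maximization problem, and the other two are minimization problems.

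\problem{sparse null space (SNS)}{\\
$\mathcal I_{\sf SNS}=$ matrix $A$\\
$S_{\sf SNS}(A)=\{N: N$ is a full null matrix for $A\}$\\
$m_{\sf SNS}(A,N)=\nnz(N)$}

\problem{densest $k$-subgraph (DkS)}{\\
$\mathcal I_{\sf DkS}=\langle G,k\rangle$, graph $G$, integer $k$\\
$S_{\sf DkS}(G,k)=\{Z: Z$ is a set of $k$ vertices of $G\}$\\
$m_{\sf DkS}(\langle G,k\rangle,Z)=$ the number of edges with both ends in $Z$}

\problem{minimum $k$-union (MkU)}{\\
$\mathcal I_{\sf MkU}=\langle G,k\rangle$, bipartite graph $G=(L,R,E)$, integer $k$\\
$S_{\sf MkU}(G,k)=\{S\subseteq L:|S|=k\}$\\
$m_{\sf MkU}(\langle G,k\rangle,S)=|\Gamma(S)|$}

\medskip
We write $\opt(A)$ for the optimum of {\sf SNS} on $A$. In approximation factors, $n$ is the number of vertices of a graph, or the number of rows plus columns of a matrix. Quasi-polynomial time means time $2^{(\log n)^{O(1)}}$.

\subsection{Matchings and null vectors}

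The following lemma lets us pass between patterns and matrices.

\begin{lemma}\label{lem:hall}
(1) Let $A$ have the matching property, and let $C$ be a set of its columns. If every $C'\subseteq C$ meets at least $|C'|$ rows, then the columns in $C$ are independent.
(2) Let $P$ be a pattern with $n$ rows and columns in total. If its ones are replaced by independent uniform integers from $\{1,\dots,100n2^n\}$, the result has the matching property with probability at least $0.99$.
\end{lemma}

\bpf
Part 1 follows from Hall's theorem. For Part 2, there are at most $2^n$ square submatrices of full term rank. The determinant of each is a nonzero polynomial of degree at most $n$ in the chosen integers. Apply the Schwartz--Zippel lemma and a union bound.
\epf

\section{Hardness of finding small dense subgraphs}\label{sec:gap}

In this section we turn a coloring instance into a bipartite graph. A $3$-coloring yields a subgraph with degrees $\Delta_L$ on the left and $\Delta_R$ on the right. If there is no $3$-coloring, then no small subgraph comes close to both of these degrees on average.

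\begin{theorem}\label{thm:gap}
There are a constant $c$ and a deterministic algorithm with the following behavior. Given a graph $H$ on $h\ge4$ vertices and integers $g\ge2$ and $\lambda\ge1$, it outputs a bipartite graph $G=(L,R,E)$ and integers $\Delta_L,\Delta_R\ge2$ and $W\ge h$. Every vertex of $L$ has degree $\Delta_L$, both $\Delta_L$ and $\Delta_R$ divide $W$, and the following hold.
\begin{enumerate}
\item If $H$ is $3$-colorable, then some $S\subseteq L$ satisfies $\Delta_L|S|=\Delta_R|\Gamma(S)|=W$.
\item If $H$ is not $3$-colorable, then for all $S\subseteq L$ with $|S|\le W^\lambda$ and all $T\subseteq R$,
\[ e(S,T)\le \frac1g\max\{\Delta_L|S|,\ \Delta_R|T|\}. \]
\end{enumerate}
The running time, the size of $G$ and the number $W^\lambda$ are all at most $2^s$, where
\[ s=\lambda\,(\log h)^c\,(\log g)^2\log(g\lambda). \]
\end{theorem}

The vertices of $G$ will be labeled local views of an encoded coloring. The usual obstacle to such a reduction is that a subgraph may ignore most of the views and take very many labels on the rest. The labels can then provide density even though no coloring exists. We prevent this by arranging that, in any small subgraph, the label at the left end of a typical edge can be recovered from the label at its right end and the position of the edge. Extra labels then add no density. A right vertex can have large degree only by extending to most of the views that contain it, and these extensions can be assembled into a coloring.

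We use the following parameters throughout the section:
\[
d=2\lceil\log(h+1)\rceil,\qquad \delta=\frac1{2400d^4},\qquad r=\lceil\delta^{-2}\ln(2g)\rceil,
\]
\[
\rho=4\lambda dr+1,\qquad \beta=6(d+2)(5\rho d+1).
\]
Let $q$ be the least prime with $q\ge(36rg(\rho+1)\beta)^2$. Note that $q\ge1000d$. Finally, put
\[
\mu=\frac{(\rho+1)\beta}{\sqrt q}\le\frac1{36rg},\qquad K=q^{(\rho-1)/2}=q^{2\lambda dr}.
\]

\subsection{Decodable residues}

For $a\in\F_q$ define the {\em node} $\alpha_a=(X-a)^\rho\in\F_q[X]$. The $q$ nodes are distinct. The next lemma is a form of the expansion theorem of Kalev and Ta-Shma \cite{KT-22}, and the proof follows their method. What matters is that $K$ can be far larger than $q$.

\begin{lemma}\label{lem:kt}
Let $\mathcal S\subseteq\F_q[X]$ be a set of at most $K$ polynomials of degree less than $\beta$. There is a decoder which, for each $f\in\mathcal S$, recovers $f$ from the pair $(a,\ f\bmod\alpha_a)$ for all but at most $\mu q$ values of $a$.
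\end{lemma}

\bpf
We claim that if $\mathcal S$ is nonempty, then some $f\in\mathcal S$ has the following property: for all but at most $\mu q$ values of $a$, no other member of $\mathcal S$ is congruent to $f$ modulo $\alpha_a$. The lemma follows from the claim. Remove such polynomials one at a time to obtain an ordering of $\mathcal S$, and let the decoder output the last polynomial in this ordering that is consistent with its input.

To prove the claim, consider the points $(a,f(a),f'(a),\dots,f^{(\rho-1)}(a))$ for $a\in\F_q$ and $f\in\mathcal S$. There are at most $qK=q^{(\rho+1)/2}$ of them. The number of monomials in $\rho+1$ variables with all exponents at most $\sqrt q$ is larger than this. Hence some nonzero polynomial $Q(X,Z_0,\dots,Z_{\rho-1})$ vanishes at all of the points. Choose one of least total degree $D$, so that $D\le(\rho+1)\sqrt q<q$.

Write $Q[f]=Q(X,f,f',\dots,f^{(\rho-1)})$. For $f\in\mathcal S$ this polynomial vanishes on $\F_q$ and has degree at most $D\beta\le\mu q<q$, so $Q[f]=0$. In particular $Q$ involves some variable $Z_j$. Take the largest such $j$, and put $Q_j=\partial Q/\partial Z_j$. This polynomial is nonzero because $D<q$, and its degree is less than $D$. It therefore fails to vanish at one of our points. So $Q_j[f]\neq0$ for some $f\in\mathcal S$, and $Q_j[f]$ has at most $\mu q$ roots.

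Let $a$ not be a root, and suppose that $\tilde f\in\mathcal S$ differs from $f$ but is congruent to it modulo $\alpha_a$. In powers of $X-a$, the lowest term of $\tilde f-f$ is $\gamma(X-a)^t$, with $\gamma\ne0$ and $j<\rho\le t<q$. Taylor expansion gives
\[
Q[\tilde f]-Q[f]\equiv Q_j[f](a)\cdot\gamma\, t(t-1)\cdots(t-j+1)\,(X-a)^{t-j}\pmod{(X-a)^{t-j+1}}.
\]
The right side is nonzero and the left side is zero, which is a contradiction.
\epf

\subsection{Building the graph}\label{sec:build}

\noindent{\bf Encoding a coloring.}
Name the vertices of $H$ by distinct nonzero strings in $\{0,1\}^{d/2}$. We view a point of $\{0,1\}^d$ as a pair of such strings, either of which may also be zero. Let $D_1,D_2,D_3\in\F_q[Y_1,\dots,Y_d]$ be the multilinear extensions of the indicators of three disjoint sets: the pairs $(u,0)$ with $u$ a vertex, the pairs $(u,u)$ with $u$ a vertex, and the pairs $(u,v)$ that are edges. Define
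\[
C(Y,z,z')=D_1\,z(z-1)(z-2)+D_2\,(z-z')+D_3\,\big((z-z')^2-1\big)\big((z-z')^2-4\big).
\]
Call a tuple $(\chi,\chi',U_1,\dots,U_d)$ of polynomials in some or all of the $Y_i$ {\em low-degree} if it meets three conditions: $\chi$ is multilinear and involves only $Y_1,\dots,Y_{d/2}$; $\chi'$ is multilinear and involves only $Y_{d/2+1},\dots,Y_d$; and every $U_i$ has degree at most $5$ in each variable. We are interested in the identity
\begin{equation}\label{eq:id}
C(Y,\chi,\chi')=\sum_{i=1}^d(Y_i^2-Y_i)\,U_i .
\end{equation}

\begin{lemma}\label{lem:arith}
If $H$ is $3$-colorable, then some low-degree tuple over $\F_q$ satisfies (\ref{eq:id}). If some low-degree tuple over an extension field of $\F_q$ satisfies (\ref{eq:id}), then $H$ is $3$-colorable.
\end{lemma}

\bpf
Take a coloring with colors $0,1,2$, and extend it by zero to the unused strings. Let $\chi$ and $\chi'$ be its multilinear extensions in the two blocks of variables. Then $C(Y,\chi,\chi')$ vanishes on $\{0,1\}^d$ and has degree at most $5$ in each variable. Divide successively by the polynomials $Y_i^2-Y_i$. The quotients $U_i$ have degree at most $5$ in each variable. The remainder is multilinear and vanishes on $\{0,1\}^d$, so it is zero.

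Conversely, evaluate (\ref{eq:id}) on $\{0,1\}^d$. For each vertex $u$ we get $\chi(u)\in\{0,1,2\}$ and $\chi'(u)=\chi(u)$. For each edge $(u,v)$ we get $\chi(u)\ne\chi'(v)$.
\epf

\noindent{\bf Faces and labels.}
Let $x\in\F_q^d$ and $J\subseteq\{1,\dots,d\}$ with $|J|\le2$. The {\em face} through $x$ with directions $J$ is the set of points that agree with $x$ outside $J$. It is a {\em point}, {\em line} or {\em plane} according as $|J|$ is $0$, $1$ or $2$. A {\em label} of this face is a low-degree tuple in the variables $(Y_i)_{i\in J}$, whose coefficients are polynomials in $\F_q[X]$ of degree at most $5\rho(d-|J|)$.

To {\em restrict} a label to the subface on which coordinate $i$ equals $a$, substitute $Y_i=\alpha_a$. The result is a label of the subface, and substitutions in different variables commute. We write $F|_x$ for the restriction of $F$ to a point $x$. A label of a point $x$ is {\em admissible} if it satisfies (\ref{eq:id}) in $\F_q[X]$ when $Y$ is set to $\alpha_x=(\alpha_{x_1},\dots,\alpha_{x_d})$. A label of a plane is admissible if its restrictions to all points of the plane are admissible.

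\begin{lemma}\label{lem:dec}
Let $\mathcal F$ be a set of at most $K$ labels of one face, and let $i$ be one of its directions. There is a decoder which, for each $F\in\mathcal F$, recovers $F$ from the pair $(a,\ F|_{Y_i=\alpha_a})$ for all but at most $6\mu q$ values of $a$.
\end{lemma}

\bpf
Write $F=\sum_{t=0}^5F_tY_i^t$. Each $F_t$ is described by at most $6(d+2)$ polynomials $f_{t,0},f_{t,1},\dots$ in $X$, each of degree at most $5\rho d$. Pack them into the single polynomial $f_t=\sum_jX^{j(5\rho d+1)}f_{t,j}$, which has degree less than $\beta$ and determines $F_t$.

Suppose that $F_0,\dots,F_{t-1}$ are known. Subtract $\sum_{t'<t}F_{t'}\alpha_a^{t'}$ from the given restriction, divide by $\alpha_a^t$, and reduce modulo $\alpha_a$. This yields $F_t\bmod\alpha_a$, and hence $f_t\bmod\alpha_a$. Now apply Lemma~\ref{lem:kt} to the set $\{f_t:F\in\mathcal F\}$. Each of the six stages fails for at most $\mu q$ values of $a$.
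\epf

\noindent{\bf The graph.}
A vertex of $L$ is a sequence $((V_1,F_1),\dots,(V_r,F_r))$ of planes with admissible labels. A vertex of $R$ is a sequence $((x_1,\sigma_1),\dots,(x_r,\sigma_r))$ of labeled points. These two vertices are adjacent when $x_t\in V_t$ and $\sigma_t=F_t|_{x_t}$ for every $t$. Put
\[
\Delta_L=q^{2r},\qquad \Delta_R=\binom d2^r,\qquad W=\binom d2^rq^{dr}.
\]
Every vertex of $L$ has degree $\Delta_L$, the divisibility conditions hold, and $h\le W\le q^{2dr}$. In particular $W^\lambda\le K$.

A labeled face is described by $O(d^2\rho\log q)$ bits, so a vertex is described by $O(\lambda d^3r^2\log q)$ bits. We have $r=O(d^8\log g)$, and $\log q=O(\log(g\lambda d))$ by Bertrand's postulate. Enumerating all descriptions and testing admissibility therefore takes time at most $2^s$ for a suitable constant $c$. The same bound holds for $K$.

\subsection{From local moves to a coloring}

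We next show that a single, sufficiently symmetric distribution on labeled planes forces $H$ to be colorable. This uses the axis-parallel low-degree test \cite{BFL-91,FGLSS-96}, in the following form. Its proof is in Appendix~\ref{app:ldt}. Let $\K=\F_q(X)$.

\begin{lemma}\label{lem:ldt}
Let $f,f_1,\dots,f_d:\F_q^d\to\K^{d+2}$. Suppose that on each line in direction $i$, the function $f_i(z)$ is obtained by substituting $Y_i=\alpha_{z_i}$ into a low-degree tuple in $Y_i$ alone. If $\sum_i\Pr_z[f(z)\ne f_i(z)]\le1/400$, then there is a low-degree tuple $\Phi$ over $\K$ such that $f(z)=\Phi(\alpha_z)$ for at least a $49/50$ fraction of all $z$.
\end{lemma}

\begin{lemma}\label{lem:moves}
For every direction $i$ and labeled point $(x,\sigma)$, let $\up_i(x,\sigma)$ be a label of the line through $x$ in direction $i$. Let $(V,F,x)$ be a random triple consisting of a plane, an admissible label of it, and a point of it. Let $I$ be the pair of directions of $V$, and let $\sigma=F|_x$. Suppose that:
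\begin{itemize}
\item[(a)] with probability $1$, for both $i\in I$, the restriction of $F$ to the line through $x$ in direction $i$ equals $\up_i(x,\sigma)$;
\item[(b)] $\Ent(I\mid x,\sigma)\ge\ln\binom d2-2\delta^2$;
\item[(c)] $\Ent(x\mid V,F)\ge2\ln q-2\delta^2$.
\end{itemize}
Then $H$ is $3$-colorable.
\end{lemma}

\bpf
Put $\theta=d\delta$, and let $\nu$ be the distribution of the labeled point $(x,\sigma)$. It is supported on admissible labeled points.

{\em Step 1: an ideal experiment.}
By (b), $\Ent(I)\ge\ln\binom d2-2\delta^2$. So $I$ is within $\delta$ of uniform, and every pair has probability at least $\binom d2^{-1}-\delta\ge d^{-2}$. Also by (b), the mutual information between $I$ and $(x,\sigma)$ is at most $2\delta^2$. This information is the average, over $I$, of the divergence from $\nu$ of the conditional distribution of $(x,\sigma)$. Each of these divergences is therefore at most $2\theta^2$. Hence for every fixed $I$, the conditional distribution of $(x,\sigma)$ is within $\theta$ of $\nu$.

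For a fixed $I$, define the {\em ideal experiment} as follows: draw $(V,F)$ from its conditional distribution given $I$, and then draw $x$ uniformly from $V$. The quantity $2\ln q-\Ent(x\mid V,F)$ is the average, over $I$, of the divergence of the conditional distribution of $(V,F,x)$ from the ideal one. By (c) and the same reasoning as before, these two distributions are within $\theta$ for every $I$.

It follows that in the ideal experiment, the distribution of $(x,F|_x)$ is within $2\theta$ of $\nu$, and the equalities in (a) hold at $x$ with probability at least $1-\theta$.

{\em Step 2: moves.}
For a labeled point $\xi=(x,\sigma)$ and $a\in\F_q$, define the labeled point $M_i^a\xi$ as follows. Its point is $x$ with coordinate $i$ changed to $a$, and its label is the restriction of $\up_i(\xi)$ to that point. Let $\xi$ be drawn from $\nu$, let $a,b$ be independent and uniform, and let $i\ne j$. We claim that
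\begin{align}
&\text{the distribution of $M_i^a\xi$ is within $5\theta$ of $\nu$,}\label{eq:stat}\\
&\Pr\big[M_j^bM_i^a\xi\ne M_i^aM_j^b\xi\big]\le5\theta.\label{eq:comm}
\end{align}

At a cost of $2\theta$ in each claim, we may take $\xi=(x,F|_x)$ from the ideal experiment for $I=\{i,j\}$. Let $x'$ be $x$ with coordinate $i$ changed to $a$, and let $x''$ be $x$ with coordinate $j$ changed to $b$. Given $(V,F)$, each of $x,x',x''$ is uniform in $V$.

If (a) holds at $x$, then $M_i^a\xi=(x',F|_{x'})$. The distribution of the latter is within $2\theta$ of $\nu$, so the total error in (\ref{eq:stat}) is at most $2\theta+\theta+2\theta$. If (a) holds at all of $x,x',x''$, then both orders in (\ref{eq:comm}) lead to the fourth corner of the rectangle, labeled by the restriction of $F$. So the total error there is at most $2\theta+3\theta$.

{\em Step 3: paths.}
Draw $\xi$ from $\nu$, and independently draw a uniform $z\in\F_q^d$. Apply the moves $M_1^{z_1},\dots,M_d^{z_d}$ to $\xi$ in this order. We arrive at the point $z$ with some label $f(z)$. Define $f_i(z)$ in the same way, but with the move in direction $i$ postponed to the end. The labeled point reached before that last move does not depend on $z_i$. So for each fixed $\xi$, the function $f_i$ has the form required in Lemma~\ref{lem:ldt}.

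By (\ref{eq:stat}) and induction, after any $t$ moves in distinct directions the distribution of the labeled point is within $5t\theta$ of $\nu$. This labeled point is independent of the coordinates of $z$ not yet used. By (\ref{eq:comm}), exchanging two consecutive moves therefore changes the final label with probability at most $5(d-2)\theta+5\theta\le5d\theta$. Fewer than $d$ exchanges turn the order defining $f$ into the order defining $f_i$. Moreover, $f(z)$ is inadmissible with probability at most $5d\theta$. Altogether,
\[
\Pr[f(z)\text{ is inadmissible}]+\sum_i\Pr[f(z)\ne f_i(z)]\le5d\theta+5d^3\theta\le6d^3\theta=\frac1{400}.
\]
Fix a starting point $\xi$ for which this bound holds over $z$ alone.

Lemma~\ref{lem:ldt} now gives a low-degree tuple $\Phi$ over $\K$ that satisfies (\ref{eq:id}) at $Y=\alpha_z$ for more than half of all $z$. The two sides of (\ref{eq:id}) have total degree at most $7d$, and $7d/q<1/2$. By the Schwartz--Zippel lemma, $\Phi$ satisfies (\ref{eq:id}) identically. Lemma~\ref{lem:arith} completes the proof.
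\epf

\subsection{From density to local moves}

With these lemmas in hand we can analyze the graph.

\bpf[ of Theorem \ref{thm:gap}]
The bounds on size and time were checked in Section~\ref{sec:build}.

{\em Part 1.}
Let $\Phi$ be the tuple given by Lemma~\ref{lem:arith}. Label every face by substituting the nodes of its fixed coordinates into $\Phi$. These labels satisfy the degree bounds and are compatible with restriction, and the plane labels are admissible. Let $S$ consist of all sequences of $r$ planes with these labels. Then $|S|=(\binom d2q^{d-2})^r$. The set $\Gamma(S)$ consists of all sequences of $r$ points with these labels, so $|\Gamma(S)|=q^{dr}$. Both $\Delta_L|S|$ and $\Delta_R|\Gamma(S)|$ equal $W$.

{\em Part 2.}
Suppose that $|S|\le W^\lambda\le K$ and $e(S,T)>B/g$, where $B=\max\{\Delta_L|S|,\Delta_R|T|\}$. We will show that $H$ is $3$-colorable.

We first discard the edges that cannot be decoded. Fix a coordinate $t\le r$. For each plane, list the labels with which it occurs in coordinate $t$ of a member of $S$. For each line, list the restrictions to it of the listed labels of the planes that contain it. A member of $S$ contributes at most one label to any given list, so every list has at most $K$ entries.

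Apply Lemma~\ref{lem:dec} to each list, using the larger of the two directions in the case of a plane. We may assume that every decoder always outputs some label of its face. The decoders of the lines define maps $\up_i^t(x,\sigma)$ as in Lemma~\ref{lem:moves}.

Consider an edge at a vertex of $S$, and let $\{i,j\}$ be the directions of $V_t$, with $i<j$. Call the edge {\em good in coordinate $t$} if the following three decodings are correct:
\begin{itemize}
\item the restriction of $F_t$ to the line through $x_t$ in direction $i$, decoded from $\sigma_t$;
\item the restriction of $F_t$ to the line through $x_t$ in direction $j$, decoded from $\sigma_t$;
\item the label $F_t$, decoded from its restriction to the line through $x_t$ in direction $i$.
\end{itemize}
For a uniformly random edge at a fixed vertex of $S$, the point $x_t$ is uniform in $V_t$. So each decoding fails with probability at most $6\mu$. Call an edge {\em good} if it is good in every coordinate. The number of edges at $S$ that are not good is at most $18r\mu\Delta_L|S|\le B/(2g)$. Hence the set $E'$ of good edges between $S$ and $T$ satisfies
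\begin{equation}\label{eq:good}
|E'|\ge\frac{B}{2g}.
\end{equation}

Now choose a uniformly random edge of $E'$. Call its ends $u=(V_t,F_t)_{t\le r}\in S$ and $v=(x_t,\sigma_t)_{t\le r}\in T$, and let $I_t$ be the pair of directions of $V_t$. The edge is determined by $u$ together with $x_1,\dots,x_r$. By subadditivity of entropy, the fact that conditioning does not increase entropy, and (\ref{eq:good}),
\begin{equation}\label{eq:down}
\sum_t\Ent(x_t\mid V_t,F_t)\ge\Ent(x_1,\dots,x_r\mid u)\ge\ln\frac{|E'|}{|S|}\ge 2r\ln q-\ln(2g).
\end{equation}
Because the edge is good, it is also determined by $v$ together with $I_1,\dots,I_r$. Indeed, $x_t$ and $I_t$ determine $V_t$, and two decodings then recover $F_t$ from $\sigma_t$. Therefore
\begin{equation}\label{eq:up}
\sum_t\Ent(I_t\mid x_t,\sigma_t)\ge\Ent(I_1,\dots,I_r\mid v)\ge\ln\frac{|E'|}{|T|}\ge r\ln\binom d2-\ln(2g).
\end{equation}

Each term on the left of (\ref{eq:down}) is at most $2\ln q$, and each term on the left of (\ref{eq:up}) is at most $\ln\binom d2$. The shortfalls from these maxima add up to at most $2\ln(2g)\le2\delta^2r$. So there is a coordinate $t$ in which both shortfalls are at most $2\delta^2$. The triple $(V_t,F_t,x_t)$ then satisfies conditions (b) and (c) of Lemma~\ref{lem:moves}. It satisfies (a), with the maps $\up_i^t$, because every edge of $E'$ is good. Thus $H$ is $3$-colorable.
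\epf

\section{Hardness of approximation}\label{sec:hard}

Theorem~\ref{thm:gap} has two adjustable parameters. Taking $g$ large gives a gap in density, which we use for the graph problems. Taking $\lambda$ large gives a gap in size, which we use for {\sf sparse null space}. In both cases we need the following consequence of Part 2, obtained by setting $T=\Gamma(S)$ and noting that $e(S,\Gamma(S))=\Delta_L|S|$. If $H$ is not $3$-colorable, then
\begin{equation}\label{eq:expand}
\Delta_R|\Gamma(S)|\ge g\,\Delta_L|S|\qquad\text{whenever }|S|\le W^\lambda.
\end{equation}
Throughout this section we may assume that $h$ is sufficiently large.

\subsection{Reduction for graph problems}

\begin{theorem}\label{thm:dks}
Let $\eps>0$. Unless NP has deterministic quasi-polynomial time algorithms, no polynomial time algorithm approximates {\sf densest $k$-subgraph} within a factor $2^{\log^{1/3-\eps}n}$. This holds even on bipartite graphs.
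\end{theorem}

\bpf
Apply Theorem~\ref{thm:gap} with $\lambda=1$ and $\log g=\lceil(\log h)^b\rceil$, where $b$ is a large constant. Replace each vertex of $L$ by $\Delta_L$ copies and each vertex of $R$ by $\Delta_R$ copies. Join two copies when the original vertices are adjacent, and put $k=2W$.

If $H$ is $3$-colorable, take all copies of the vertices in $S$ and $\Gamma(S)$. These $k$ vertices induce $\Delta_L\Delta_RW$ edges.

Suppose that $H$ is not $3$-colorable, and consider any $k$ vertices. Let $y_u$ and $z_v$ be the fractions of the copies of $u\in L$ and $v\in R$ that they include. The number of induced edges is $\Delta_L\Delta_R\sum_{(u,v)\in E}y_uz_v$, and we have
\[
0\le y_u,z_v\le1,\qquad\sum_uy_u\le\frac{2W}{\Delta_L},\qquad\sum_vz_v\le\frac{2W}{\Delta_R}.
\]
The two bounds on the right are integers, so the bilinear sum is maximized over this region by $0/1$ vectors. These are the indicators of sets $S$ and $T$ with $\Delta_L|S|\le2W$ and $\Delta_R|T|\le2W$. In particular $|S|\le W$. By Part 2 of Theorem~\ref{thm:gap}, the number of induced edges is at most $\Delta_L\Delta_R\cdot2W/g$.

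The two cases differ by a factor $g/2$. The reduction runs in quasi-polynomial time, and the graph has $n$ vertices with $\log n=O((\log h)^{3b+c})$. If $b$ is large enough in terms of $\eps$, then $g/2>2^{\log^{1/3-\eps}n}$.
\epf

\begin{corollary}\label{cor:mku}
Under the same assumption, no polynomial time algorithm approximates {\sf minimum $k$-union} within a factor $2^{\log^{1/3-\eps}n}$.
\end{corollary}

\bpf
Use $G$ itself, with the same $g$ and $\lambda$, and put $k=W/\Delta_L$. If $H$ is $3$-colorable, some $k$ vertices of $L$ have $W/\Delta_R$ neighbors. (So if $|L|<k$, we may reject $H$ at once.) Otherwise, by (\ref{eq:expand}), every $k$ vertices of $L$ have at least $gW/\Delta_R$ neighbors.
\epf

\subsection{Reduction for generic matrices}

Theorem~\ref{thm:gap} gives a pattern in which a single sparse null vector is hard to find. To obtain hardness for a whole basis, we add many columns that can be cancelled cheaply only by using such vectors. This follows the plan of Gottlieb and Neylon \cite{GN-10}, who prevent the added columns from sparsifying one another by means of a Vandermonde matrix. We have no control over the entries, so we use the polynomial design of Nisan and Wigderson \cite{NW-94} for that purpose.

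\begin{theorem}\label{thm:sns}
For every $\eps>0$, a deterministic quasi-polynomial time algorithm maps a graph $H$ to a pattern $P$ and a number $\tau$, such that every realization $A$ of $P$ with the matching property satisfies the following.
\begin{enumerate}
\item If $H$ is $3$-colorable, then $\opt(A)\le\tau$.
\item If $H$ is not $3$-colorable, then $\opt(A)>2^{\log^{1-\eps}n}\,\tau$.
\end{enumerate}
Consequently, unless NP has bounded-error randomized quasi-polynomial time algorithms, no polynomial time algorithm approximates {\sf sparse null space} within $2^{\log^{1-\eps}n}$ on rational matrices with the matching property.
\end{theorem}

\bpf
Apply Theorem~\ref{thm:gap} with $g=2$ and $\lambda=\lceil(\log h)^b\rceil$, where $b$ is a large constant. Define a pattern $P_0$ with $2\Delta_L$ columns for each $u\in L$ and $\Delta_R$ rows for each $v\in R$. It has a one wherever the corresponding $u$ and $v$ are adjacent. Give $P_0$ one further row of all ones, called its {\em anchor}. Let $n_0$ be the total number of rows and columns of $P_0$.

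Choose a prime $\ell$ between $W^{\lambda/2}/2$ and $W^{\lambda/2}$. Let $j$ be the least integer for which $p=\ell^j$ is at least $2\ell^2n_0^2$. Then $j=O(s)$ is polylogarithmic in $h$, and in particular $j\le\ell$.

The pattern $P$ consists of $\ell^2$ diagonal blocks equal to $P_0$, indexed by $\F_\ell^2$, together with $p$ {\em extra} columns. There is one extra column for each polynomial $\phi$ over $\F_\ell$ of degree less than $j$. It has ones exactly in the anchors of the $\ell$ blocks $(a,\phi(a))$. Put $\tau=4W\ell p$.

{\em Part 1.}
In each block, the set $S$ of Theorem~\ref{thm:gap} gives $2W$ columns that meet only $W$ rows besides the anchor. A maximum matching of these columns into those $W$ rows leaves some column unmatched. So including the anchor raises the term rank, and hence the rank, by one. It follows that some combination of these $2W$ columns equals the unit vector at the anchor.

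Each extra column can therefore be cancelled by at most $2W\ell$ block columns. This gives $p$ null vectors, each of which involves exactly one extra column. Together with a basis for the null space of each block, they form a basis for the null space of $A$. The number of nonzero entries is at most
\[ p(1+2W\ell)+\ell^2n_0^2\le\tau. \]

{\em Part 2.}
Put $K'=\ell^2/(4j)$, so that $K'\le W^\lambda$. We claim that any set of $i\le K'$ columns meets at least $i$ rows. It suffices to check that block columns meet enough non-anchor rows in their own block, and that extra columns meet enough anchors.

A set of $i$ columns in one block arises from a set $S\subseteq L$ with $|S|\le i\le2\Delta_L|S|$. By (\ref{eq:expand}) it meets $\Delta_R|\Gamma(S)|\ge i$ non-anchor rows.

Two extra columns share fewer than $j$ anchors. So $i\le\ell/j$ extra columns meet at least $i\ell-\binom i2j\ge i\ell/2\ge i$ anchors. A larger set of extra columns contains $\lfloor\ell/j\rfloor\ge\ell/(2j)$ of them, and so meets at least $\ell^2/(4j)=K'$ anchors. This proves the claim.

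By Lemma~\ref{lem:hall}, every nonzero null vector of $A$ has more than $K'$ nonzero entries. The extra columns span a space of dimension at most $\ell^2$, so the null space has dimension at least $p-\ell^2\ge p/2$. Therefore
\[
\frac{\opt(A)}{\tau}>\frac{pK'/2}{4W\ell p}=\frac{\ell}{32jW}\ge\frac{W^{\lambda/2-1}}{64j}\ge2^\lambda.
\]
Since $p<2\ell^3n_0^2$, we have $\log n=O(s)$, which is at most $(\log h)^{b+c+1}$ for large $h$. If $b$ is large enough in terms of $\eps$, then $\lambda\ge\log^{1-\eps}n$.

For the final assertion, fill in $P$ at random as in Lemma~\ref{lem:hall}, and run the approximation algorithm on the result. With probability at least $0.99$, comparing the size of its output with $2^{\log^{1-\eps}n}\tau$ decides whether $H$ is $3$-colorable.
\epf

\appendix

\section{The low-degree test}\label{app:ldt}

For completeness we prove Lemma~\ref{lem:ldt}. The argument is in the style of \cite{BFL-91,FGLSS-96}.

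\bpf[ of Lemma \ref{lem:ldt}]
We use induction on $t\le d$, for functions $f,f_1,\dots,f_t$ on $\F_q^t$ and low-degree tuples in $Y_1,\dots,Y_t$. Put $\eta=\sum_{i\le t}\Pr[f\ne f_i]$. The inductive claim is that if
\[ \eta\le\frac1{200}\Big(1-\frac5q\Big)^t, \]
then some low-degree tuple agrees with $f$ on at least a $49/50$ fraction of the points. Since $q\ge1000d$, we have $(1-5/q)^d\ge1/2$, so the case $t=d$ gives the lemma. The case $t=0$ is trivial.

We first show that agreement $1/2$ is enough. Let a low-degree tuple $\Phi$ agree with $f$ on a fraction $\gamma\ge1/2$ of the points, and let $\psi$ be the indicator of agreement. Consider a line in direction $i$, on which $f$ and $f_i$ differ at a fraction $\eta'$ of the points. On this line, $\Phi$ and $f_i$ either coincide or agree in at most $5$ points. In both cases the variance of $\psi$ on the line is at most $\eta'+5/q$. By the Efron--Stein inequality, the variance of $\psi$ is at most the sum, over the directions, of its average variance on lines. Thus
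\[ \gamma(1-\gamma)\le\eta+\frac{5t}q\le\frac1{100}, \]
and so $1-\gamma\le1/50$.

It remains to find such a tuple. For $a\in\F_q$ put $\eta(a)=\sum_{i\le t}\Pr[f\ne f_i\mid z_t=a]$. These numbers average to $\eta$. So the six smallest of them are at most $\eta q/(q-5)\le\frac1{200}(1-5/q)^{t-1}$. Let $a_1,\dots,a_6$ be the corresponding values of $a$.

By induction, on each slice $z_t=a_j$ there is a low-degree tuple $\Phi_j$ in $Y_1,\dots,Y_{t-1}$ that differs from $f$ on at most a $1/50$ fraction of the slice. It then differs from $f_t$ on at most a $1/50+1/200=1/40$ fraction. Define $\Phi$ by interpolation in $Y_t$, one component at a time. If a component is allowed degree $D$ in $Y_t$, interpolate the corresponding components of $\Phi_1,\dots,\Phi_{D+1}$ at the nodes $\alpha_{a_1},\dots,\alpha_{a_{D+1}}$. The resulting tuple is low-degree.

On at least a $1-6/40$ fraction of the lines in direction $t$, all six tuples $\Phi_j$ agree with $f_t$ where the line crosses their slices. On each such line $\Phi$ coincides with $f_t$. Hence $\Phi$ agrees with $f$ on at least a $1-6/40-1/200>1/2$ fraction of the points.
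\epf

\end{document}
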